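# Configuration spaces of simply connected closed manifolds are homotopy invariant

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that homotopy equivalent simply connected closed smooth manifolds have $\Sigma_k$-equivariantly homotopy equivalent configuration spaces of $k$ points, for every $k$. In particular, their unordered configuration spaces are homotopy equivalent.

## 1. Introduction

Let $\mathrm{Conf}_k(M)\subset M^k$ be the space of $k$ distinct ordered points in $M$, and let $B(M,k)=\mathrm{Conf}_k(M)/\Sigma_k$. Kallel [K1] studies the homology of $B(M,k)$ through Poincaré duality with truncated symmetric products. The main conjecture in the subject goes beyond homology. It says that, for $M$ closed and simply connected, the homotopy type of $\mathrm{Conf}_k(M)$ depends only on that of $M$ (see [K2, §5] and [CH]). The best previous results are the following.

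- Levitt [Le] proved invariance of $\Omega\,\mathrm{Conf}_k(M)$, and of $\mathrm{Conf}_2(M)$ for 2-connected $M$.
- Aouina and Klein [AK] proved invariance after suspension. Knudsen [Kn] also treats the stable homotopy type of $B(M,k)$.
- Campos–Willwacher [CW] and Idrissi [I] proved invariance of the real homotopy type.
- Cirici and Horel [CH] determined the tame homotopy type for varieties of Tate type.
- The preprint [HI] treats $c$-connected manifolds. It gives equivalences for a number of points bounded in terms of $c$, and equivalences of certain Postnikov truncations for any number of points.

Longoni and Salvatore [LS] showed that invariance fails for lens spaces. We prove the conjecture for smooth manifolds, integrally and equivariantly.

**Theorem A.** *Let $f:M\to N$ be a homotopy equivalence of simply connected closed smooth $d$-manifolds. For every $k$ there is a $\Sigma_k$-equivariant homotopy equivalence*
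$$\mathrm{Conf}_k(M)\simeq \mathrm{Conf}_k(N).$$
*Hence $B(M,k)\simeq B(N,k)$. If $d\ge5$, the equivalence can be chosen to cover $f^k$ up to equivariant homotopy.*

For example, the infinitely many pairwise non-homeomorphic smooth manifolds homotopy equivalent to $\mathbb{CP}^3$ have equivalent configuration spaces for all $k$. According to [K2, §5], no non-homeomorphic pair with this property was known.

For $d\le4$ the manifolds are homeomorphic, by the classification of surfaces and the theorems of Perelman and Freedman. So we assume $d\geq5$, and orient $M$ and $N$ so that $\deg f=1$.

**Method.** We treat all open sets defined by diagonals at once. They form a category with products, and this reduces the theorem to a *linear* problem (§2). That problem is governed by a limit over graphs (§3). Trees and bivalent vertices cancel (§4). Orthogonal calculus replaces homotopy fixed points of graph automorphism groups by homotopy orbits, after which a dimension count handles every connected graph except the circle (§5). The circle is handled by a Frobenius map (§6).

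The dimension count is modelled on Kontsevich's graph complexes, as used in [CW, I]. Section 6 is modelled on the formula for topological cyclic homology in [NS]. The groups $H_*(LN,N)$ appearing there also govern two-point configurations in [NaS].

**Conventions.** Diagrams, limits and colimits are $\infty$-categorical. Except in §2.2, we fix a prime $p$ and take chains over $\mathbb F_p$. Complexes are graded homologically, with homology groups $\pi_i$. A complex has *finite type* if it is bounded below and each $\pi_i$ is finite. For a diagram on a poset with an initial element, $\mathrm{tfib}$ is the fibre of the map from the initial value to the limit of the others.

## 2. Reduction to a linear problem

Let $\Pi_S$ be the lattice of partitions of a finite set $S$, with the discrete partition $0$ as least element. We identify $Q\in\Pi_S$ with its set of blocks, and write $\Delta_Q\cong N^Q$ for the corresponding diagonal of $N^S$. A map $g:S\to V$ gives $g^*:N^V\to N^S$, and a partition $g_*Q$ defined by $(g^*)^{-1}\Delta_Q=\Delta_{g_*Q}$.

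For a pair of spaces over $B$, let $C_B(-,-)$ be the local system on $B$ of relative chains of the homotopy fibres. Using $f^S:M^S\to N^S$, put
$$T^M(S,Q)=C_{N^S}(M^S,M^S-\Delta_Q),\qquad T^N(S,Q)=C_{N^S}(N^S,N^S-\Delta_Q).$$
These are covariant in $Q$, and $g$ induces maps $T(V,g_*Q)\to T(S,Q)$ covering $g^*$.

**Theorem B.** *For every $p$ there is a coherent natural transformation $T^M\to T^N$ that is the identity for $S=\emptyset$.*

In this section we deduce Theorem A from Theorem B.

### 2.1. From linear maps to $p$-adic maps

For a nonempty downward closed $O\subset\Pi_S$, put $N_O=N^S-\bigcup_{Q\notin O}\Delta_Q$. Let $\mathcal O$ be the category of pairs $(S,O)$. A morphism $(V,O')\to(S,O)$ is a map $g:S\to V$ such that $Q\notin O$ implies $g_*Q\notin O'$. Disjoint union gives finite products in $\mathcal O$, and the functors $M_O$ and $N_O$ preserve them. Let $N_O^\wedge$ be the fibrewise $p$-completion of $N_O$ over $N^S$.

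**Proposition 2.1.** *There are maps $\theta_p:M_O\to N_O^\wedge$ covering $f^S$, coherently natural on $\mathcal O$.*

*Proof.* Mayer–Vietoris gives $C_{N^S}(M^S,M_O)\simeq\lim_{Q\notin O}T^M(S,Q)$, naturally on $\mathcal O$, and likewise for $N$. Taking the fibre of the map from $T(S,0)$, we obtain from Theorem B a natural map
$$C_{N^S}(M_O)\to C_{N^S}(N_O).\tag{1}$$

Let $\mathcal C$ be the $\infty$-category of elements of the functor $M_O$. For an object $(S,O,x)$, let $Y(S,O,x)$ be the homotopy fibre of $N_O\to N^S$ over $f^S(x)$. It is simply connected and of finite type. We must show that $\lim_{\mathcal C}Y^\wedge_p$ is nonempty.

We use two facts about $p$-profinite spaces [Lu, §3].

- Continuous cochains carry limits to colimits of $E_\infty$-algebras.
- The materialization functor to spaces preserves limits and is conservative. It takes the $p$-profinite completion of a simply connected finite type space to its $p$-completion.

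It therefore suffices to show that the $E_\infty$-algebra $\mathrm{colim}_{\mathcal C^{op}}C^*(Y)$ is nonzero. Since $\mathcal C$ has finite products, $\mathcal C^{op}$ is sifted, so this colimit is computed in complexes. The map (1) is a point of $\lim_{\mathcal C}C_*(Y)$. It defines a linear form on the colimit sending the unit to $1$. ∎

### 2.2. From $p$-adic maps to integral maps

An *adelic isomorphism* between finitely generated abelian groups is a family of isomorphisms $A'\otimes\mathbb Z_p\to A\otimes\mathbb Z_p$, one for each $p$. These are the objects of an abelian category. Call one *integral* if it comes from an isomorphism $A'\to A$, and *unipotent* if it is a finite extension of integral ones.

A subgroup is determined by its completions. So subobjects and quotients of integral objects are integral, and the unipotent objects form a Serre class. The sum of all integral subobjects is integral. Hence a unipotent object with a group action has an invariant filtration with integral quotients.

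**Lemma 2.2.** *The maps $\theta_p$ are $p$-adic equivalences. They induce unipotent adelic isomorphisms on the homotopy groups of the fibres over $N^S$.*

*Proof.* We read $p$-adic homology as the Pontryagin dual of cohomology with $\mathbb Z/p^\infty$ coefficients. The map induced by $\theta_p$ on $H_*(M^S,M^S-\Delta_Q)$ is linear over $H^*(N^S)$ and preserves the image of the fundamental class. By Poincaré duality, that class generates both source and target as the cyclic module $H^*(N^Q)$. These maps therefore form an integral isomorphism.

Mayer–Vietoris and induction on $|\Pi_S-O|$ show that the maps on $H_*(M_O)$ form a unipotent adelic isomorphism. The unipotent class is closed under tensor product and Tor with integral objects, and $H_*(K(A,n))$ is integral if $A$ is. The usual Serre class induction over the Postnikov tower gives unipotence on $\pi_*(M_O)$. The long exact homotopy sequence finishes the proof. ∎

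**Lemma 2.3.** *Let $B$ be a connected complex with finite skeleta. Consider two finite towers of fibrations over $B$ whose $m$-th fibres are identified with $K(A_m,n_m)$. Here $n_m\ge2$, and $A_m$ is a local system of finitely generated abelian groups on $B$. Suppose that their fibrewise $p$-completions are equivalent for every $p$, compatibly with the identifications. Then the towers are equivalent.*

*Proof.* First let a finitely generated nilpotent group $G$ act nilpotently on a finitely generated abelian group $A$. We claim:

- elements lying in the same $G^\wedge_p$-orbit in $A\otimes\mathbb Z_p$ for all $p$ lie in the same $G$-orbit;
- stabilizers commute with $p$-completion.

Let $A_0$ be the last term of a central filtration of $A$. By induction on its length, we may assume that the two elements agree modulo $A_0$, and that $G$ fixes their class. If $x$ is one of them, $g\mapsto gx-x$ is then a homomorphism $G\to A_0$. Both claims follow from exactness of $p$-completion on finitely generated nilpotent groups, since a finitely generated abelian group embeds in the product of its completions.

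Let $\mathcal M_m$ be the moduli space of such towers of length $m$, and let $\mathcal M_m^p$ be its analogue for the systems $A_i\otimes\mathbb Z_p$. We show by induction that:

- $\pi_0\mathcal M_m\to\prod_p\pi_0\mathcal M_m^p$ is injective;
- each component of $\mathcal M_m$ is nilpotent of finite type, and maps to a component of $\mathcal M^p_m$ by $p$-completion.

The fibre of $\mathcal M_m\to\mathcal M_{m-1}$ over a tower with top space $Z$ has homotopy groups $\pi_j=H^{n_m+1-j}(Z;A_m)$. In the $p$-adic case these are tensored with $\mathbb Z_p$. By the Serre spectral sequence, the fundamental group of the base acts nilpotently on them in both cases. The $p$-adic action is continuous, since finite index subgroups of a finitely generated nilpotent pro-$p$ group are open. The claim on orbits now gives injectivity. The claim on stabilizers and the long exact homotopy sequence give the second assertion. ∎

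*Proof of Theorem A.* Take $|S|=k$ and $O=\{0\}$. Passing to homotopy orbits, the $\theta_p$ give fibrewise $p$-adic equivalences between $B(M,k)$ and $B(N,k)$ over $(N^k)_{h\Sigma_k}$. By Lemma 2.2, the two Moore–Postnikov towers have refinements satisfying the hypothesis of Lemma 2.3. So they are equivalent up to any given height.

Since $B(M,k)$ is finite dimensional, an equivalence at large height lifts to a map $B(M,k)\to B(N,k)$ over $(N^k)_{h\Sigma_k}$. On universal covers this is a homology isomorphism, because both have no homology above degree $dk$. It is therefore a homotopy equivalence, and its lift is the required equivariant equivalence. ∎

## 3. A limit over graphs

### 3.1. The category

Let $\mathcal I$ have objects $a=(g:S\to V,\ P\le Q)$, where $S,V$ are finite and $P,Q\in\Pi_S$. A morphism to $b=(g':S'\to V',P'\le Q')$ is a pair $h:S'\to S$, $v:V\to V'$ with
$$g'=vgh,\qquad h_*P'\le P,\qquad Q\le h_*Q'.$$
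Disjoint union makes $\mathcal I$ symmetric monoidal.

Let $\Gamma_a$ be the bipartite graph with edge set $S$, *white* vertices $V$ and *black* vertices $Q$. Define $\gamma_P$ in the same way, with $P$ in place of $Q$. Put $\ell(a)=b_1(\Gamma_a)$.

Every morphism factors through $(vg,h_*P',h_*Q')$ as a *merge* followed by an *unfolding*.

- A merge has $h=\mathrm{id}$. It refines $P$, identifies vertices of the same colour, and adds isolated white vertices.
- In an unfolding $a\to b$, the graph $\Gamma_a$ arises from $\Gamma_b$ by folds and by adding *singletons*. A fold identifies two edges at a white vertex, together with their black ends. A singleton is an edge whose black end is univalent.

Thus $\ell$ is nondecreasing along morphisms.

The *core* of a graph is its largest subgraph with all valences at least 2. A graph is *tree-free* if it equals its core. Let $P^\flat\le P$ be obtained by making each edge outside the core of $\gamma_P$ a block of its own. The operation $\flat$ is monotone and idempotent. Let $\mathcal P$ be the poset of those $P\le Q$ with $P=P^\flat$.

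Call a functor $E$ from $\mathcal I$ to complexes *admissible* if it inverts the deletion of singletons and the maps $(g,P,Q)\to(g,P^\flat,Q)$. Let $L_n(E)$ be its limit over the objects with $|S|,|V|\le n$.

**Lemma 3.1.** *For admissible $E$, the fibre of $L_n(E)\to L_{n-1}(E)$ is $\Lambda_n(E)^{h\Sigma_n}$. Here, for $S=\{1,\dots,n\}$,*
$$\Lambda_n(E)=\mathop{\mathrm{tfib}}_{R\in\Pi_S}\ \lim_{P\le Q}E'(S\to S/R,P,Q),$$
*where $E'=E$ if $Q$ has no singletons and $E'=0$ otherwise.*

*Filter $\Lambda_n(E)$ by the ranks of $R$ and $Q$. The associated graded is a sum over the tree-free graphs $(R,Q)$ of terms $C_R\otimes\mathrm{tfib}_{\mathcal P^{op}}E$. The complex $C_R$ is finite, and is a tensor product over the blocks of $R$.*

*Proof.* The projection from $\mathcal I$ to the twisted arrow category of finite sets is a cartesian fibration. So we may first take the limit over $P\le Q$.

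Among arrows between sets of size at most $n$, the bijections of $n$-element sets receive no morphisms from other arrows. In the complementary subcategory, the arrows between smaller sets are initial: the category of factorizations of such a map through smaller sets is contracted by passing to images.

The fibre is therefore given by the $\Sigma_n$-homotopy fixed points of the total fibre over arrows under $\mathrm{id}_S$. Passing to images again, we may restrict to the arrows $S_0\to S/R$ with $S_0\subset S$. By admissibility, the total fibre over $S_0$ removes exactly the partitions $Q$ with a singleton. This proves the formula.

The term for $(R,Q)$ is $C_R\otimes\mathrm{fib}\big(E(Q)\to\lim_{P<Q}E(P)\big)$, where $C_R$ is spanned by the chains from $0$ to $R$. By cofinality of $\flat$, we may restrict to $P=P^\flat$. If the graph is not tree-free, then $Q^\flat<Q$ is the largest such $P$, and the fibre vanishes. ∎

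All the comparison maps in this proof are restrictions along functors compatible with disjoint union. The proof also applies verbatim to finite sets with an action of a fixed finite group.

### 3.2. The coefficients

For an open neighbourhood $U$ of $\Delta_P\subset N^S$, let $\mathcal E_U$ be $C_U(U,U-\Delta_Q)$, regarded as a sheaf and extended by zero. Pull it back along $g^*f^V:M^V\to N^S$, and take sections with support:
$$F(a)=\lim_U\ R\Gamma_{\Delta_{g_*P}}(M^V;\mathcal E_U).$$
The system is constant on the cofinal family of tubular neighbourhoods.

For a morphism $(h,v)$ and a neighbourhood $U'$ of $\Delta_{P'}$, the set $U=(h^*)^{-1}U'$ is a neighbourhood of $\Delta_P$. The map $h^*$ takes $(U,U-\Delta_Q)$ to $(U',U'-\Delta_{Q'})$, and pullback along $v^*$ respects supports. So $F$ is a functor on $\mathcal I$. External products make it symmetric monoidal.

Let $\Gamma_a/\gamma_P$ be the homotopy pushout of the sets $\pi_0\gamma_P\leftarrow P\to Q$. It is $\Gamma_a$ with the loops of $\gamma_P$ killed. For a finite group $K$, let $\mathcal T_K$ be the thick subcategory of complexes with $K$-action generated by those induced from proper subgroups.

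**Lemma 3.2.**

(a) *$F(a)\simeq C_*\mathrm{Map}(\Gamma_a/\gamma_P,N)[-d\chi(\Gamma_a)]$, naturally in $P$.*

(b) *$F$ is admissible and inverts the unfoldings that preserve $\ell$.*

(c) *Let $a^+$ be obtained by joining a black vertex of $a$ to a new white vertex, the new edge being its own block of $P$. Consider the map $F(a)\to F(a^+)$ that adds the white vertex, adds a singleton there, and then merges. It is an equivalence.*

(d) *If $K$ acts on $a$, put $a_K=(S\to V/K,P,Q)$. The fibre of $F(a)\to F(a_K)$ lies in $\mathcal T_K$.*

*Under (a), the equivalences in (b) and (c) agree on homology, up to nonzero scalars, with those induced by the evident homotopy equivalences of graphs.*

*Proof.* (a) By excision and the Thom isomorphism, $\mathcal E_U$ restricts on $N^P$ to $i_!\mathbb F_p[d(|S|-|Q|)]$. Here $i_!$ denotes homotopy pushforward along $N^Q\to N^P$. Poincaré duality on the support $M^{\pi_0\gamma_P}$ gives
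$$F(a)\simeq C_*\big(M^{\pi_0\gamma_P}\times^h_{N^P}N^Q\big)[d(|S|-|Q|-|V|)].$$
Now use that $f$ is an equivalence.

(b) Replacing $P$ by $P^\flat$ does not change the homotopy type of $\Gamma_a/\gamma_P$. Deleting a singleton changes neither the sheaf nor the support. A fold preserves $\ell$ exactly when its two black ends are distinct. In that case the square formed by $N^Q\to N^P$ and $N^{Q'}\to N^{P'}$ is transverse and homotopy cartesian, so again the sheaf and the support are unchanged.

(c) Up to a shift, the map of sheaves is pushed forward from the collapse map $\mathbb F_p\to\delta_!\mathbb F_p[d]$ on $N^Q\times N$. Here $\delta$ is the graph of the projection to the chosen block. Taking sections over the new factor $M$ is a finite limit, so it commutes with the pushforward. For each $y\in N$, the resulting map $\mathbb F_p\to R\Gamma(M;f^*y_!\mathbb F_p[d])\simeq\mathbb F_p$ is an equivalence by Poincaré duality.

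(d) Let $D$ be an invariant closed tubular neighbourhood of the support. The fibre is the cochain complex of $(D,\partial D\cup D^K)$ with local coefficients. This pair is a finite relative $K$-complex without fixed cells. ∎

Taking $U=N^S$ maps $F(a)$ to the mapping complex from $T^M(V,g_*P)$ to $T^N(S,Q)$. The limit of these mapping complexes over $\mathcal I$ is the end computing natural transformations $T^M\to T^N$. Since $L_0(F)=\mathbb F_p$, Theorem B follows from the next statement, which occupies the rest of the paper.

**Theorem C.** *The fibre of $\lim_nL_n(F)\to L_0(F)$ is connective.*

## 4. Removing trees and bivalent vertices

Let $(X_n)$ be a tower of finite type complexes with an action of a compact Lie group $G$. Call it *pro-$j$-connective* if, for each $n$, the map $X_{n'}\to\tau_{<j}X_n$ is equivariantly null for large $n'$. Equivalently, $\mathrm{colim}_n[X_n,A[i]]_G=0$ for all $i<j$ and all finite $\mathbb F_p[\pi_0G]$-modules $A$. For $j=0$ we say *pro-connective*.

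Call the tower *tame* if $X=\lim X_n$ has finite type and $(X_n/X)$ is pro-$j$-connective for every $j$. Both notions are preserved by extensions and homotopy orbits. A tame tower with connective limit is pro-connective.

### 4.1. Strata

For the core of $\Gamma_a$, let $c$ be the number of components, $q$ the sum of $(\text{valence}-2)$ over black vertices, and $e$ the number of black vertices of valence at least 3. Then $(\ell,-c,-q,e)$ is lexicographically nondecreasing along morphisms.

Indeed, a merge preserving $\ell$ either lowers $c$ or leaves the core unchanged. A fold preserving $\ell$ changes the core only if both edges lie in it. At a white vertex of core valence at least 3, it raises $q$. At a bivalent one, it contracts the path between two black vertices. This preserves $q$, and lowers $e$ exactly when both have valence at least 3.

Let $\rho$ be the core with its bivalent vertices erased. The *stratum* $\sigma$ of $\rho$ consists of the objects with this reduced core. For each $\ell$ there are finitely many strata. The case analysis also shows:

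> $(*)$ A merge stays in a stratum if and only if it preserves the core. An unfolding $a\to b$ stays in a stratum if and only if $h$ identifies core edges of $b$ only in pairs at bivalent white vertices, and spares at least one such vertex on each circle component and on each edge of $\rho$ with two black ends.

The poset $\mathcal P$ depends only on $\rho$.

Suppose that $\rho$ has no circle components, or that it is a single circle. Put $G=\mathrm{Aut}(\rho)$ in the first case and $G=O(2)$ in the second. Identifications of the reduced core with $\rho$ form a $G$-torsor $\mathrm{Fr}$ over $\sigma$. Let $F_\sigma$ be $F$ on $\sigma$ and zero elsewhere, and put
$$X_n(\rho)=L_n(F_\sigma\otimes C^*\mathrm{Fr}).$$
Then $X_n(\rho)^{hG}=L_n(F_\sigma)$.

Let $z_j=(S\to V,Q)$ be the circle with $j$ black vertices. Write $z_j(P)$ for the corresponding object of $\mathcal I$.

**Proposition 4.1.** *The tower $X_n(\rho)$ is tame. If $\rho$ has no circle components, its limit is connective. If $\rho$ is a circle, then for each $j$ its limit $X$ has a $C_j$-equivariant restriction equivalence*
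$$X\simeq\mathrm{fib}\big(F(z_j(Q))\to F(z_j(0))\big)[-1].\tag{2}$$
*In particular, $X\simeq C_*(LN,N)[-2]$ as a complex, where $LN$ is the free loop space.*

### 4.2. Proof of Proposition 4.1

**Step 1: tree components.** Let $C\subset S$ be the set of core edges, and let $a^\circ=(C\to g(C),P^\flat,Q^\flat)$. There is a pruning zigzag
$$a^\circ\to(C\to V,P^\flat,Q^\flat)\leftarrow(g,P^\flat,Q^\flat)\to(g,P^\flat,Q)\leftarrow a.$$
Since $F$ inverts the backward arrows, we obtain $\pi_iF(a^\circ)\to\pi_iF(a)$.

Grow the trees one edge at a time, using Lemma 3.2(b) and (c). This shows that the map is injective. Its image $E_i(a)$ is the Künneth summand in which each tree component contributes its class of degree zero. The zigzag is natural for merges in $\sigma$, and unfoldings in $\sigma$ induce equivalences that preserve Künneth summands. So $E_i$ is a subfunctor of $\pi_iF_\sigma$, and it inverts all morphisms of $\sigma$ that preserve $P^\flat$.

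The quotient is admissible and vanishes on tree-free graphs. By Lemma 3.1 it contributes nothing, so we may replace $\pi_iF_\sigma$ by $E_i$.

**Step 2: $E_i$ depends only on $P^\flat$.** Pass to the cover of $\sigma$ defined by $\pi_0\mathrm{Fr}$. Recording the white vertices inside each edge of $\rho$ gives a functor to a category $\mathcal S$ of subdivisions.

If $\rho$ has no circles, $\mathcal S$ is a product of categories of finite linear orders and injections, the orders being nonempty for edges with two black ends. It is contractible. For the circle, $\mathcal S$ is the category of nonempty finite cyclic orders and injections, with classifying space $BS^1$. In both cases $\mathcal S$ is simply connected.

Under the identifications $E_i(a)\cong E_i(a^\circ)$, a merge acts by refining $P^\flat$. For an unfolding $a\to b$, push the pruning zigzag of $b$ forward along $h$. This reduces us to the case $b=b^\circ$ with $h$ surjective, where by $(*)$ the morphism is determined by its image in $\mathcal S$. Every composable pair in $\mathcal S\times\mathcal P^{op}$ lifts to the cover, by starting at its last object and folding.

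Thus $E_i$ descends to $\mathcal S\times\mathcal P^{op}$. It inverts the morphisms of $\mathcal S$, so it is pulled back from $\mathcal P^{op}$.

**Step 3: a small model.** The limit $L_n$ is a cellular cochain complex. Its cells are the bisimplices
$$(S_0\to\cdots\to S_m;\ P_0\le\cdots\le P_r),\qquad |S_j|\le n,\quad P_j\in\Pi_{S_0}.$$
The coefficient of such a cell is the value at $(S_0\to S_m,P_0,P_r)$. Only cells for which this object lies in $\sigma$ contribute.

At a point with barycentric coordinates $t_0,\dots,t_m$, say that $S_{j-1}\to S_j$ happens at time $t_0+\dots+t_{j-1}$. Given a framing, record the times at which the core edges at each white vertex become equal. This gives a point of a pointed $G$-space $Z_\rho$, defined as follows.

Let $J$ be the free topological monoid on $[0,1]$ with unit $0$. Let $J_1\subset J$ consist of the words containing the letter $1$. If $\rho$ has no circles, $Z_\rho$ is the smash product of the following factors:

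- for each white vertex, the nerve of the partition lattice of its half-edges, modulo chains missing the bottom or the top;
- for each edge with two black ends, $J/(J_1\cup\{\text{empty word}\})$;
- for each other edge, $J/J_1$.

For the circle, view a nonempty cyclic word as a metric circle in which the letter $t$ is an arc of length $t$. Then $Z_\rho$ consists of such words with a marked point on the circle. The empty word and the words containing $1$ are collapsed to the base point.

Record also the chain $P_0^\flat\le\dots\le P_r^\flat$. By $(*)$, a face leaves $\sigma$ exactly when it maps to the base point or its chain misses the top of $\mathcal P$. We obtain an equivariant map
$$\widetilde C^*(Z_\rho^{(n)})\otimes\mathrm{tfib}_{\mathcal P^{op}}E_i\longrightarrow L_n(E_i\otimes C^*\mathrm{Fr}),\tag{3}$$
where $Z_\rho^{(n)}$ is the part with at most $n$ core edges.

To see that (3) is an equivalence, filter by the number of core edges. In the associated graded, label these edges by a fixed set $C$. The left side corresponds to the cells with $S_0=C$, every $S_j$ a quotient of $C$, and $P_j=P_j^\flat$.

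Any cell is deformed to such a cell by two prisms. The first uses $P_j^\flat\le P_j$. The second uses the inclusions of the images of $C$ in the $S_j$. The prisms preserve the core and commute with the faces that preserve it. A prism over any other face counts as zero in the associated graded. They are therefore chain homotopies, and (3) is an equivalence.

**Step 4: the homotopy type of the model.** The homotopy $w\mapsto t\cdot w\cdot t$ contracts $J/J_1$, compatibly with reversal of words. Hence taking the largest letter is an equivariant homotopy equivalence
$$J/(J_1\cup\{\text{empty word}\})\to[0,1]/\partial=S^1.$$
If $\rho$ has no circles, $Z_\rho$ is thus $G$-equivalent either to a point or to a sphere whose dimension is the number of edges of $\rho$. By compactness of the $Z_\rho^{(n)}$, the tower (3) is tame.

For the circle, the largest-letter map $Z_\rho\to S^1$ is a homology equivalence on the fixed points of every finite subgroup of $O(2)$.

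- For the trivial group, the locus where the marked point lies between letters is $J/(J_1\cup\{\text{empty word}\})$. The quotient by it is the contractible space $S^2\wedge J/J_1$.
- The fixed set of a rotation group is another copy of $Z_\rho$.
- A point fixed by a reflection consists of half a word and two letters on the axis, which may be $0$. The fixed set is the contractible space $[0,1]/1\wedge J/J_1\wedge[0,1]/1$ with the empty word collapsed.
- The dihedral case combines the last two.

After suspension, the map is therefore an equivariant homotopy equivalence for each finite subgroup. Restriction from $O(2)$ to the dihedral group of order $2p$ is injective on cohomology with coefficients in any $\mathbb F_p$-complex, since the relevant circle bundle has Euler class divisible by $p$. So (3) is tame in this case too.

The cell $(S\to V;\,0\le Q)$ of $z_j$ maps to the words $(t,\dots,t)$, and so with degree one to $S^1$. Restriction to this cell defines (2), and it is an equivalence for each $E_i$.

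**Step 5: conclusion.** Automorphisms of tree-free graphs act freely on $\mathrm{Fr}$. By Lemma 3.1, $L_n(-\otimes C^*\mathrm{Fr})$ therefore lowers connectivity by a bounded amount for each fixed $n$. It also kills $\tau_{<0}F_\sigma$, since tree-free graphs have $\chi\le0$. By Step 4, the limit over $n$ of (3) has a lower bound independent of $i$. The Postnikov tower of $F_\sigma$ now gives tameness of $X_n(\rho)$, and the equivalence (2).

It remains to count degrees when there are no circles. By the Künneth formula we may treat one component, with $\ell\ge2$ loops. It has at most $3(\ell-1)$ edges.

The number $2b_1(\gamma_P)-c(\gamma_P)$ strictly increases along $\mathcal P$, as one sees by merging black vertices one at a time. So chains in $\mathcal P$ have length at most $2\ell-1$.

Since $N$ is simply connected, $H_0\mathrm{Map}(\Gamma/\gamma_P,N)$ is constant in $P$ and has zero total fibre. By Lemma 3.2(a), the lowest possible degree is therefore
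$$d(\ell-1)+1-(2\ell-1)-3(\ell-1)=(d-5)(\ell-1)\ge0.\qquad∎$$

## 5. The filtration by loop order

Proposition 4.1 does not yet prove Theorem C, because $X_n(\rho)^{hG}$ is usually unbounded below. We need a filtration whose quotients are homotopy orbits.

### 5.1. A twist

Regard $H_1(\Gamma_a;\mathbb R)$ as a subspace of $\mathbb R^S$. For a morphism $a\to b$, consider the linear maps $\lambda:H_1\Gamma_a\to H_1\Gamma_b$ for which $h_*\lambda$ is the inclusion. They are injective and closed under composition. They form a nonempty affine space, since folds are surjective on $H_1$. This contractible choice gives a symmetric monoidal functor
$$F_W(a)=F(a)\otimes S^{W\otimes H_1\Gamma_a},$$
which is also functorial in the inner product space $W$. We have $F_0=F$.

**Lemma 5.1.** *Lemma 3.2(d) holds for $F_W$. Moreover, $\Lambda_n(F_W)$ lies in the thick subcategory generated by free $\Sigma_n$-complexes, so all its Tate constructions vanish.*

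*Proof.* The inclusion $H_1\Gamma_a\subset H_1\Gamma_{a_K}$ is an equality on $K$-invariants. This gives the first claim.

Let $1\ne K\le\Sigma_n$, and let $\kappa\neq0$ be its orbit partition. Modulo $\mathcal T_K$, we may compute $\Lambda_n$ using only invariant $R,P,Q$. By the first claim, we may then replace $R$ by $R\vee\kappa$. The total fibre over $R$ now vanishes, because the resulting limit over $R>0$ is the value at $\kappa$. So $\Lambda_n(F_W)\in\mathcal T_K$.

An object of $\mathcal T_K$ is killed by a power of the Euler class of the reduced regular representation. It is therefore a retract of its tensor product with a finite $K$-complex without fixed points. Induction on $|K|$ finishes the proof. ∎

### 5.2. Orthogonal calculus

To have Künneth formulas for infinite limits, we regard complexes in this section as profinite, that is, as objects of the opposite category via duality. This changes neither limits nor homotopy orbits of finite type complexes.

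Put $\mathbb S_\ell(W)=S^{W\otimes\mathbb R^\ell}$. For a functor $\Phi$ of $W$, put $\partial_\ell\Phi=\mathrm{Nat}(\mathbb S_\ell,\Phi)$, with its $O(\ell)$-action. We use the following facts from Weiss [W, §§1–2 and Example 5.7].

- $\partial_\ell$ is a finite limit, and $\Phi=0$ if all $\partial_\ell\Phi$ vanish.
- $\partial_\ell(E\otimes S^{W\otimes U})$ is zero if $\dim U<\ell$, and is $E\otimes\mathrm{Iso}(\mathbb R^\ell,U)_+$ if $\dim U=\ell$.

Say that $\Phi$ has *degree* at most $\ell$ if $\partial_j\Phi=0$ for $j>\ell$. The left adjoint $\Theta\mapsto(\mathbb S_\ell\otimes\Theta)_{hO(\ell)}$ of $\partial_\ell$ is fully faithful, and its values are called *$\ell$-homogeneous*. If $\Phi$ has degree at most $\ell$, the cofibre of the counit has smaller degree. Iterating gives the finite decreasing *Weiss filtration*, whose $\ell$-th quotient is $\ell$-homogeneous.

We need two formal consequences.

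1. The norm from $(\mathbb S_\ell\otimes\Theta)_{hO(\ell)}$ to the suitably shifted homotopy fixed points is a $\partial_\ell$-equivalence. So functors of degree at most $\ell$ are generated under limits by the $E\otimes\mathbb S_j$ with $j\le\ell$. It follows that degrees add under tensor products, and that top derivatives multiply by induction from $O(i)\times O(j)$ to $O(i+j)$.
2. Call a finite decreasing filtration *good* if its $\ell$-th quotient has degree at most $\ell$. There are no nonzero maps from $\ell$-homogeneous functors to functors of smaller degree. So the Weiss filtration is left adjoint to forgetting a good filtration. It is therefore oplax symmetric monoidal, and on cocommutative coalgebras its comparison with a good coalgebra filtration is a coalgebra map.

Filter $F_W$ by the subfunctors supported where $\ell(a)\ge\ell$. This gives a good filtration of $L_n(F_W)$. The top derivative of its $\ell$-th quotient is $L_n(F^{[\ell]})$, where
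$$F^{[\ell]}(a)=F(a)\otimes\mathrm{Iso}(\mathbb R^\ell,H_1\Gamma_a)_+$$
if $\ell(a)=\ell$, and $F^{[\ell]}(a)=0$ otherwise.

Let $\Theta_{\ell,n}$ be the top derivative of the $\ell$-th *Weiss* quotient of $L_n(F_W)$. There is a comparison map
$$\Theta_{\ell,n}\to L_n(F^{[\ell]}).\tag{4}$$
By Lemma 5.1, the $n$-th layer of $L_\bullet(F_W)$ is $\Lambda_n(F_W)_{h\Sigma_n}$. Filtering this by $\ell$ gives homogeneous quotients, and hence gives its Weiss filtration. So on $n$-th layers, (4) is the norm
$$\Lambda_n(F^{[\ell]})_{h\Sigma_n}\to\Lambda_n(F^{[\ell]})^{h\Sigma_n}.\tag{5}$$

**Proposition 5.2.** *For each $\ell\ge1$, the $O(\ell)$-tower $\Theta_{\ell,\bullet}$ is pro-connective.*

*Proof of Theorem C.* The only tree-free graph with $\ell=0$ is empty. Evaluating at $W=0$, the fibre of $L_n(F)\to L_0(F)$ therefore has a natural finite filtration with quotients $(\Theta_{\ell,n})_{hO(\ell)}$, for $1\le\ell\le n$.

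The map to this fibre from stage $n'$ factors through the quotient by filtration degrees greater than $n$. As $n'$ varies, these quotients form a pro-connective tower. So the map is zero on negative homology for large $n'$. All groups are finite, so there is no $\lim^1$ term. ∎

### 5.3. Reduction of Proposition 5.2 to $\ell=1$

Let $F^{[\ell]}_{nc}\subset F^{[\ell]}$ be the subfunctor supported on graphs whose core has no circle component. The tower $L_n(F_{nc}^{[\ell]})$ has a finite filtration by strata, with quotients
$$\big(X_n(\rho)\otimes\mathrm{Iso}(\mathbb R^\ell,H_1\rho)_+\big)^{h\mathrm{Aut}\,\rho}.$$
The automorphisms of a tree-free graph without circle components act faithfully on $H_1$, and hence freely on the space of frames. These homotopy fixed points are therefore homotopy orbits. By Proposition 4.1, $L_\bullet(F_{nc}^{[\ell]})$ is pro-connective.

Now dualize, and consider all $\ell$ together. By §5.2, disjoint union makes
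$$\mathcal A=(\Theta_{\ell,n}^\vee)\ \longleftarrow\ \mathcal A'=(L_n(F^{[\ell]})^\vee)\ \longrightarrow\ \mathcal A''=(L_n(F_{nc}^{[\ell]})^\vee)$$
a diagram of commutative algebras in sequences of $O(\ell)$-complexes, filtered by $n$. We call $\ell$ the weight. In each algebra the weight zero part is the unit.

For such an algebra put $\overline{\mathcal A}=\mathcal A\otimes_{\mathrm{Sym}\,\mathcal A_1}\mathbb F_p$. This is a finite construction in each weight, because $\Sigma_m$ acts freely on $O(m)/O(1)^m$. We claim that
$$\overline{\mathcal A}\xleftarrow{\ \simeq\ }\overline{\mathcal A'}\xrightarrow{\ \simeq\ }\mathcal A''.\tag{6}$$

It suffices to check this on the associated graded for $n$. Let $\mathcal R=(\Lambda_n(F^{[\ell]})^\vee)$, a commutative algebra in symmetric sequences. By (5), the map $\mathrm{gr}\,\mathcal A'\to\mathrm{gr}\,\mathcal A$ is the norm $\mathcal R_{h\Sigma}\to\mathcal R^{h\Sigma}$. On duals of finite type symmetric sequences, orbits and fixed points are exact symmetric monoidal functors, and the norm is monoidal. So this identification is multiplicative, and both functors commute with the construction $\mathcal R\mapsto\overline{\mathcal R}$.

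Under the filtration of Lemma 3.1, the associated graded of $\mathcal R$ is the free commutative algebra on the terms of connected tree-free graphs. The generators of weight one are the circles. So $\overline{\mathcal R}$ is the part without circle components. On that part the norm is an equivalence, again by faithfulness on $H_1$. This proves (6).

Filter $\mathrm{Sym}\,\mathcal A_1$ by weight. This filters $\mathcal A$, finitely in each weight, with associated graded $\mathrm{Sym}\,\mathcal A_1\otimes\mathcal A''$. The convolution product of towers is interleaved with their levelwise product. So, up to pro-isomorphism, $\Theta_{\ell,\bullet}$ is a finite extension of the towers
$$\mathrm{Ind}_{(O(1)\wr\Sigma_m)\times O(\ell-m)}^{O(\ell)}\ \Theta_{1,\bullet}^{\otimes m}\otimes L_\bullet(F_{nc}^{[\ell-m]}).$$
These are pro-connective if $\Theta_{1,\bullet}$ is.

## 6. One loop

We prove that $\Theta_{1,\bullet}$ is tame with connective limit. For odd $p$, a transfer argument lets us ignore the $O(1)$-action. For $p=2$, all constructions below are $O(1)$-equivariant.

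Write $\mathbb T=SO(2)$ and $K=C_p$. Let $X_n$ be the tower of Proposition 4.1 for the circle, and put $A_n=L_n(F^{[1]})=X_n^{h\mathbb T}$.

### 6.1. A Frobenius map

Let $\mathcal I^K$ be the category of objects of $\mathcal I$ with $K$-action. The group $BK$ acts on it. Let $\mathcal I^K\to\mathcal J$ be the homotopy quotient, whose fibres are $BK$. For a functor $E$ on $\mathcal I$, the fibrewise Tate construction $a\mapsto E(a)^{tK}$ is a functor on $\mathcal J$. Restriction gives
$$\mathrm{can}:L_n(E)\to B_n(E):=\lim_{\mathcal J_{\le n}}E(a)^{tK}.$$

On $\mathcal I^K$ there is a natural zigzag
$$a\to a_K\leftarrow a/K,\tag{7}$$
and the functor $a\mapsto a/K$ factors through $\mathcal J$. For $E=F_W$, the first arrow is a Tate equivalence by Lemma 5.1. We obtain a transformation $F_W(a/K)\to F_W(a)^{tK}$, and hence a second map $\varphi:L_n(F_W)\to B_n(F_W)$. The zigzag is itself a homotopy $\varphi\simeq\mathrm{can}$.

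Since $\ell(a/K)\le\ell(a)$, both maps descend to the quotient of $F_W$ supported where $\ell\le1$. Apply $\partial_1$ to this quotient. The complex $F^{[1]}(a)$ is a sum over the two orientations of the core. Project its Tate construction to the summands in which the generator of $K$ rotates the oriented circle by $1/p$ of a turn. This condition is invariant under morphisms in the stratum.

Let $B_n$ be the resulting summand of $B_n(F^{[1]})$. We have constructed a map
$$\Theta_{1,n}\to\mathrm{fib}(\mathrm{can}-\varphi:A_n\to B_n).\tag{8}$$

**Lemma 6.1.** *The map (8) is an equivalence, and $\mathrm{can}$ is the canonical map $X_n^{h\mathbb T}\to X_n^{t\mathbb T}$.*

*Proof.* We compare $n$-th layers. By Lemma 3.1 for $K$-sets, the layer of $B_n(E)$ is a product over the $K$-sets $S$ of size $n$. For nontrivial $S$ the factor is
$$(\Lambda_n(E)^{tK})^{h(\mathrm{Aut}_K(S)/K)},$$
since non-invariant chains of partitions do not contribute to the Tate construction. Only nontrivial $S$ contribute to $B_n$.

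The component of $\varphi$ in such a factor uses only the objects $(S_0\to S/R)/K$, which have size less than $n$. So it is null on the $n$-th layer, compatibly for $F_W$ and its quotient. For $F_W$ itself these factors vanish, by Lemma 5.1. By naturality, (8) is therefore given on layers by the canonical map from $\Lambda_n(F^{[1]})_{h\Sigma_n}$ to the fibre of $\mathrm{can}$.

By Lemma 3.1, the layers vanish for odd $n$. For $n=2j$, the complex $\Lambda_n(F^{[1]})$ is induced from a finite type complex $Y$ with an action of the rotation group $C_j$. On layers, $\mathrm{can}$ is then
$$Y^{hC_j}\to(Y^{tK})^{h(C_j/K)},$$
with target zero if $p\nmid j$. By [NS, Lemma II.4.1] and transfer, the target is $Y^{tC_j}$. So the fibre is $Y_{hC_j}$, and (8) is an equivalence.

The Euler class $t$ of the oriented core circle acts on $A_n$ and $B_n$, and commutes with $\mathrm{can}$. It is invertible on $B_n$, because it restricts to a generator of $H^2(K;\mathbb F_p)$. It is locally nilpotent on the fibre of $\mathrm{can}$, which we have just seen is bounded below. Hence $B_n=A_n[t^{-1}]=X_n^{t\mathbb T}$. ∎

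The circle of $a/K$ is the quotient of that of $a$ by $K$. Its Euler class pulls back on $\mathcal I^K$ to $pt=0$. Therefore
$$\varphi\circ t\simeq0,\tag{9}$$
compatibly in $n$. Thus $(\mathrm{can}-\varphi)\circ t\simeq t\circ\mathrm{can}$. The fibre sequence for a composite gives
$$X_n[-1]\to(X_n)_{h\mathbb T}[-1]\to\Theta_{1,n}.$$
By Proposition 4.1, $\Theta_{1,\bullet}$ is tame. Its limit is the fibre of
$$\mathrm{can}-\varphi:X^{h\mathbb T}\to X^{t\mathbb T}.$$

### 6.2. The limit is connective

Since $N$ is simply connected, $H_0(LN,N)=0$. So $\pi_iX=0$ for $i<-1$, and the fibre $X_{h\mathbb T}[1]$ of $\mathrm{can}$ is connective. That is, $\mathrm{can}$ is bijective on $\pi_i$ for $i\le-1$ and surjective on $\pi_0$. We must prove the same for $\mathrm{can}-\varphi$.

For $z\in\pi_iX^{h\mathbb T}$, let $\bar z\in\pi_iX$ be its underlying class. If $\bar z=0$, then $z$ is divisible by $t$, and $\varphi z=0$ by (9). This settles the degrees $i<-1$.

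For $i=-1,0$, the Serre spectral sequence shows that
$$H_{i+2}(\Omega N)\to H_{i+2}(LN,N)=\pi_iX,\qquad y\mapsto[y],$$
is surjective. Let $\psi$ be induced by the $p$-th power map of $\Omega N$. In the convolution algebra of $H_*(\Omega N)$ we have $\psi^m=\eta\epsilon+(\mathrm{id}-\eta\epsilon)^{*p^m}$. So $\psi^m$ vanishes on reduced homology in degrees less than $p^m$.

**Lemma 6.2.** *Let $i\in\{-1,0\}$ and $\bar z=[y]$. Then $\varphi z=\mathrm{can}\,z'$ for some $z'$ such that $\bar z'$ is a scalar multiple of $[\psi y]$.*

*Proof.* Restrict to the $K$-invariant cell of $z_p$ used in (2). Its quotient by $K$ is the cell of $z_1$. The image of $\varphi z$ in $X^{tK}$ is therefore obtained from $\bar z$ by the zigzag (7).

We compute this zigzag for $a=z_p(0)$, on sections supported at a point $(x,\dots,x)$. On the diagonal, the stalk of $C_{N^2}(N^2,N^2-\Delta)$ is the reduced chain complex of $\Omega N_+\wedge S^d$. Let $\bar R$ be the reduced regular representation of $K$. The zigzag becomes
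$$C_*((\Omega N)^p)\to\widetilde C_*\big((\Omega N)^p_+\wedge S^{d\bar R}\big)\leftarrow C_*(\Omega N).$$
The left map is the Euler class $S^0\to S^{d\bar R}$. The right map is the diagonal combined with the same Euler class. So the right map lifts equivariantly through the left one, as the diagonal.

The left term maps to $F(z_p(0))=C_*(LN)$ by concatenation of loops. Thus the image of $\varphi z$ in $X^{tK}$ comes from a class of $X^{hK}$ whose underlying class is a multiple of $[\psi y]$. By Lemma 3.2, the identifications (2) for $j=1$ and $j=p$ differ on homology only by a scalar.

Choose $z'$ with $\mathrm{can}\,z'=\varphi z$. Then $\bar z'$ differs from that multiple of $[\psi y]$ by a transfer from $\pi_iX_{hK}$. Since $i\le0$, the Gysin sequence shows that $\pi_iX_{hK}$ is spanned by the images of $\pi_iX$ and $\pi_{i-1}X_{h\mathbb T}$. On the first, the transfer is multiplication by $p$, which is zero. On the second, it gives the underlying classes of elements of $\ker(\mathrm{can})$. Correcting $z'$ by such an element proves the lemma. ∎

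For surjectivity, iterate the lemma to obtain $z,z',\dots,z^{(m)}$. Since $\psi$ is nilpotent, we may assume that $z^{(m)}$ has underlying class zero. Then
$$(\mathrm{can}-\varphi)(z+z'+\dots+z^{(m)})=\mathrm{can}\,z.$$
So $\mathrm{can}-\varphi$ is surjective in degrees $-1$ and $0$.

For injectivity in degree $-1$, suppose that $\mathrm{can}\,z=\varphi z$. Then $z=z'$. Since $\psi=0$ on $H_1(\Omega N)$, we get $\bar z=0$. Hence $\varphi z=0$, and so $z=0$.

Thus $\Theta_{1,\bullet}$ is pro-connective. This completes the proof of Proposition 5.2, and with it the proofs of Theorems C, B and A. ∎
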